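\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cbar}{\widehat{\mathbb C}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\confdim}{\operatorname{confdim}_{AR}}
\newcommand{\Proof}{{\noindent\sc Proof.} }
\newcommand{\eop}{\hspace*{\fill}$\rule{.55em}{.55em}$\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Planar boundaries and Kleinian groups]{Hyperbolic groups with planar boundaries are virtually Kleinian}
\author{Claude}
\date{Autonomous unpublished manuscript}

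\begin{document}

\begin{abstract}
We prove that a word hyperbolic group whose boundary embeds in the two-sphere is virtually a convex-cocompact Kleinian group. We also prove that a non-elementary convergence group of the sphere which is uniform on its limit set is conjugate to a group of M\"obius transformations. No assumption is made on torsion. Both results are deduced from the recent solution of Cannon's conjecture through an embedding theorem which is independent of it: such a convergence group is a quasiconvex retract of a hyperbolic group with two-sphere boundary.
\end{abstract}

\maketitle

\section{Introduction}

A discrete subgroup of $PSL_2(\mathbb C)$ is called {\it Kleinian}. It acts on the hyperbolic space $\HH^3$ and on its sphere at infinity $\cbar$, and it is {\it convex-cocompact} when it acts cocompactly on some non-empty closed convex subset of $\HH^3$. These groups are central to Thurston's theory of $3$-manifolds, and they are among the first examples of Gromov's word hyperbolic groups \cite{Gr}. The boundary of such a group is a copy of its limit set, so it is {\it planar}, that is, homeomorphic to a subset of $S^2$. We show that, up to finite index, this property singles them out among hyperbolic groups.

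\subsection{Characterizations of convex-cocompact Kleinian groups}

\subsubsection{Planar boundaries}
Our main result is the following.

\begin{theorem}\label{thm:main}
Every word hyperbolic group with planar boundary has a finite index subgroup isomorphic to a convex-cocompact Kleinian group.
\end{theorem}

This is Conjecture 1.6 of Ha\"{\i}ssinsky \cite{Ha}. Passing to a finite index subgroup is necessary \cite[\S\,8]{KK}. The case of the circle is due to Casson and Jungreis \cite{CJ} and to Gabai \cite{Ga}. Ha\"{\i}ssinsky obtained the conclusion when the Ahlfors regular conformal dimension $\confdim G$ is less than $2$, and when $G$ is cubulated \cite[Thms.\,1.9 and 1.10]{Ha}. Theorem \ref{thm:main} removes these hypotheses. The case of the sphere is Cannon's conjecture, a proof of which was released by OpenAI in a recent preprint.

\begin{theorem}[{OpenAI, \cite[Thm.\,1.1]{OA1}}]\label{thm:cannon}
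A hyperbolic group with boundary homeomorphic to $S^2$ acts on $\HH^3$ by isometries, properly, cocompactly and with finite kernel.
\end{theorem}

Part of Theorem \ref{thm:main} follows from Theorem \ref{thm:cannon} by known arguments. Kapovich and Kleiner reduced the case of the Sierpi\'nski carpet to that of the sphere by doubling \cite{KK}. Ha\"{\i}ssinsky reduced the general case to these two when $G$ has no element of order two \cite[Thm.\,1.13, Cor.\,1.14]{Ha}. So the theorem was available for groups with a finite index subgroup free of such elements.

This restriction comes from strong accessibility: the hierarchy of splittings over elementary subgroups is known to terminate when there is virtually no $2$-torsion \cite{LT,Hi}. The same restriction appears in the work of Hruska and Walsh on relatively hyperbolic groups \cite{HW}. One cannot dismiss it by expecting all hyperbolic groups to be virtually torsion-free. That property is equivalent to the residual finiteness of all hyperbolic groups \cite{KW}, to which a counterexample has been announced \cite{OA2}. Our argument does not use strong accessibility. With $2$-torsion, Theorem \ref{thm:main} appears to be new even if the boundary contains no carpet.

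\subsubsection{Planar actions}
Let $G$ be a group of homeomorphisms of $S^2$, possibly reversing orientation. We say that $G$ is {\it topologically convex-cocompact} if it is a convergence group, its limit set $\La$ has at least three points, and it acts cocompactly on the distinct triples of $\La$. Such a group is hyperbolic, and $\La$ is a model for its boundary \cite{Bo1}. The main new step is the following embedding theorem.

\begin{theorem}\label{thm:embed}
Every topologically convex-cocompact group is a retract, and an almost malnormal quasiconvex subgroup, of a hyperbolic group with boundary homeomorphic to $S^2$.
\end{theorem}

The limit set may be disconnected and may have local cut points. The lack of an embedding of this kind is pointed out in \cite{Ha}, after Corollary 1.14. The construction also keeps track of the action outside the limit set, and this leads to a classification.

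\begin{theorem}\label{thm:conj}
Every topologically convex-cocompact group is conjugate, by a homeomorphism $S^2\to\cbar$, to a convex-cocompact discrete subgroup of $\Isom(\HH^3)$.
\end{theorem}

This was proved in \cite[Cor.\,1.20]{Ha} for torsion-free groups with $\La\ne S^2$ and $\confdim G<2$.

A convergence group $G$ of $S^2$ is {\it covered} by another one $G'$ if there is a monotone surjection $S^2\to S^2$ which is equivariant for an isomorphism $G'\to G$ and is a homeomorphism over the domain of discontinuity of $G$. Martin and Skora conjectured that $G'$ can always be taken in $\Isom(\HH^3)$ \cite{MS}. The geometrically finite case is proved in \cite[Thm.\,1.2]{HW} for groups with virtually no $2$-torsion, provided that the limit set contains no carpet or that the relative Cannon conjecture holds. Theorem \ref{thm:conj} and the unpinching theorem of \cite{HW} give the following.

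\begin{corollary}\label{cor:ms}
A non-elementary geometrically finite convergence group of $S^2$ whose maximal parabolic subgroups are word hyperbolic is covered by a convex-cocompact discrete subgroup of $\Isom(\HH^3)$.
\end{corollary}

\subsubsection{Further characterizations}
Theorem \ref{thm:main} yields an analogue of Kuratowski's planarity criterion.

\begin{corollary}\label{cor:kur}
A hyperbolic group is virtually the fundamental group of a compact $3$-manifold if and only if its boundary contains no topological copy of the graphs $K_5$ and $K_{3,3}$.
\end{corollary}

It also extends the quasi-isometric rigidity theorem \cite[Thm.\,1.2]{Ha}, where the target is $\HH^3$.

\begin{corollary}\label{cor:qi}
Let $Y$ be a proper geodesic hyperbolic space with planar boundary, for instance a complete simply connected $3$-manifold of curvature at most $-1$. A finitely generated group which embeds quasi-isometrically in $Y$ is virtually a convex-cocompact Kleinian group.
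\end{corollary}

\begin{rmk}{\rm We use Theorem \ref{thm:cannon} as stated and do not reprove it. Theorems \ref{thm:main} and \ref{thm:conj} and the three corollaries depend on it. Theorem \ref{thm:embed} and Sections \ref{sec:conv}--\ref{sec:sphere} do not. Independently of \cite{OA1}, this paper therefore shows that Ha\"{\i}ssinsky's conjecture, with arbitrary torsion, is equivalent to Cannon's.}
\end{rmk}

\subsection{Outline of the paper and of the proofs}

\subsubsection{Planar topology}
Let $G$ be topologically convex-cocompact, with non-empty domain of discontinuity $\Om$. In Section \ref{sec:conv} we show that $\Om/G$ is compact, and we choose an invariant triangulation of $\Om$ which is flag and has no squares.

\subsubsection{Reflection groups}
If $G$ were the group of a compact $3$-orbifold with boundary $\Om/G$, we could close up this orbifold by covering its boundary with mirrors meeting at right angles. This is Thurston's orbifold trick (see \cite{Ka}), and in higher dimensions it is Davis's reflection group trick \cite{Da1}. We have no such orbifold. In Section \ref{sec:refl} we show that a mapping cylinder over the Rips complex is an adequate substitute. We obtain a hyperbolic group $\G=W\rtimes G$ with the rational cohomology at infinity of a closed aspherical $3$-manifold. The computation follows Davis \cite{Da2}.

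\subsubsection{Duality}
In Section \ref{sec:sphere} we prove that such a group has boundary $S^2$. For torsion-free groups this goes back to Bestvina and Mess \cite{BM,Be}. We need a version with torsion, since $\G$ is not known beforehand to be virtually torsion-free.

\subsubsection{Conclusion}
In Section \ref{sec:char}, Theorem \ref{thm:cannon} turns $W$ into a reflection group of $\HH^3$. The boundary of its fundamental polyhedron is a copy of $\Om$, which gives Theorem \ref{thm:conj}. We then apply this to the rigid vertex groups of the JSJ decomposition, and two results of \cite{Ha} finish the proof of Theorem \ref{thm:main}.

\section{Convergence group actions}\label{sec:conv}

Background on convergence groups is in \cite{Bo3}. Every sequence of distinct elements of such a group has a {\it collapsing} subsequence: there are limit points $a$ (attracting) and $b$ (repelling) such that it converges to $a$ locally uniformly outside $b$. For a hyperbolic group acting on its boundary, $a$ is the limit of the subsequence in $G\cup\partial G$.

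In this section and the next, $G$ is topologically convex-cocompact with limit set $\La=\partial G$, and $\Om=S^2\setminus\La$ is non-empty. The action on $\Om$ is properly discontinuous. The action on $\La$ is minimal, so $\Om$ is dense.

\subsection{Cocompactness}
The next lemma is a form of the Ahlfors finiteness theorem, cf.\ \cite{MS} and \cite[\S\,5]{Ha}. We give a direct proof which allows torsion.

\begin{lemma}\label{lma:cocompact}
The quotient $\Om/G$ is compact.
\end{lemma}

\Proof We use the round metric. Choose $r\in(0,1/4)$ so that every distinct triple of $\La$ has a $4r$-separated image under $G$. We claim that each $\la\in\La$ has an open neighborhood $V_\la\subset S^2$ and an element $g\in G$ with
\begin{equation}\label{eq:exp}
g^{-1}\big(B(gx,r)\big)\subset B(x,r/2)\qquad\text{for all }x\in V_\la .
\end{equation}
Take $\mu\in\La\setminus\{\la\}$, a sequence $\la_k\to\la$ in $\La\setminus\{\la,\mu\}$, and $g_k\in G$ making $(\la,\la_k,\mu)$ $4r$-separated. The $g_k$ leave every finite set, so we may assume that they collapse. The repelling point is $\la$, for otherwise $g_k\la$ and $g_k\la_k$ would have the same limit. Hence, for large $k$, the image under $g_k$ of $S^2\setminus B(\la,r/4)$ lies in $B(g_k\mu,r)$, and so misses $B(g_k\la,2r)$. The claim follows with $g=g_k$ and $V_\la=B(\la,r/4)\cap g^{-1}B(g\la,r)$.

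Let $N=\bigcup V_\la$. It suffices to show that every orbit in $\Om$ meets the compact set $S^2\setminus N$. Suppose that $x\in\Om$ and $Gx\subset N$. Applying (\ref{eq:exp}) repeatedly, we find $h_n\in G$ and points $x_n=h_n^{-1}x$, with $h_0=1$, such that
$$h_m^{-1}h_n\big(B(x_n,r)\big)\subset B(x_m,r/2)\qquad\text{for }m<n .$$
In particular the $h_n$ are distinct. Along a subsequence they collapse, with attracting point $a$ and repelling point $b$, and $x_n$ tends to some $y$. If $y\ne b$, then $x=h_nx_n$ tends to $a\in\La$, which is false. If $y=b$, then $h_n(S^2)\subset B(x,r/2)\cup B(a,r)$ for large $n$, which is also false.\eop

\begin{lemma}\label{lma:limit}
Let $x_n\in\Om$ tend to $\la\in\La$. Then $x_n=g_ny_n$, where the $y_n$ lie in a compact subset of $\Om$ and $g_n\to\la$ in $G\cup\partial G$.
\end{lemma}

\Proof Lemma \ref{lma:cocompact} provides $g_n$ and $y_n$, and the $g_n$ leave every finite set. Along any collapsing subsequence the $y_n$ stay away from the repelling point. So the attracting point is $\lim g_ny_n=\la$.\eop

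\subsection{Invariant triangulations}
A simplicial complex is {\it flag} if every finite set of pairwise adjacent vertices spans a simplex. It has {\it no squares} if every $4$-cycle has a diagonal.

\begin{proposition}\label{prop:triang}
The surface $\Om$ has a flag triangulation $L$ with no squares on which $G$ acts simplicially, with finite stabilizers and finitely many orbits of simplices.
\end{proposition}

\Proof Finite groups of homeomorphisms of $S^2$ are conjugate into $O(3)$ by Ker\'ekj\'art\'o's theorem \cite{Ko}. So $\Om/G$ is a $2$-orbifold, and it is compact by Lemma \ref{lma:cocompact}. Lift a triangulation in which the singular locus is a subcomplex, and subdivide to get an invariant simplicial triangulation of $\Om$.

Now apply Dranishnikov's subdivision \cite{Dr}. Its vertices are the old vertices $v$, the old edges $uv$, and the pairs $(v,t)$ where $v$ is a vertex of an old triangle $t$. Each $t=\{v_1,v_2,v_3\}$ is cut into the ten triangles
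$$\{(v_1,t),(v_2,t),(v_3,t)\},\quad \{v_iv_j,(v_i,t),(v_j,t)\},\quad \{v_i,v_iv_j,(v_i,t)\}\qquad(i\ne j).$$
This pattern is symmetric, so the subdivision is $G$-invariant. The subdivision of any simplicial $2$-complex is flag and has no squares \cite{Dr}, \cite[\S\,2]{PS}. Indeed, by inspection, three pairwise adjacent vertices form one of the listed triangles, and two non-adjacent vertices have at most two common neighbors, which are then adjacent.\eop

The link of each vertex of $L$ is then a cycle of length at least $5$ without chords.

\section{The reflection group}\label{sec:refl}

Let $S$ be the vertex set of $L$, and let
$$W=\langle\, S\mid s^2=1\ (s\in S),\ st=ts\ (s,t\text{ adjacent in }L)\,\rangle$$
be the associated right-angled Coxeter group. The group $G$ acts on $W$ by permuting the generators, and we set $\G=W\rtimes G$. This group is generated by a finite generating set of $G$ together with a finite set $S_0$ of representatives of $S/G$. From now on, homology and cohomology have rational coefficients.

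\begin{theorem}\label{thm:gamma}
The group $\G$ is hyperbolic, and $G$ is an almost malnormal quasiconvex retract of $\G$. Moreover, $H^k(\G;\Q\G)$ has dimension one for $k=3$ and vanishes for $k\neq3$.
\end{theorem}

We recall some facts from \cite{Da3}. Each involves finitely many generators at a time, so it is harmless that $S$ is infinite. The subgroup $W_T$ generated by a non-empty set $T\subset S$ is finite exactly when $T$ is a simplex of $L$. Let $\ell$ be the word length and let $\In(w)=\{s\in S:\ell(ws)<\ell(w)\}$. This is a simplex if $w\ne1$. When $W_T$ is finite, the coset $wW_T$ has a unique shortest element and a unique longest element. The former is $w$ exactly when $T\cap\In(w)=\emptyset$, and the latter is $w$ exactly when $T\subset\In(w)$.

The Cayley graph $\mathcal K$ of $(W,S)$ is the $1$-skeleton of a CAT(0) cube complex, so it is a median graph. Each conjugate $r$ of a generator defines a {\it wall}, made of the edges flipped by $r$. It cuts $\mathcal K$ into two halves which are exchanged by $r$, and its edges all have the same label. A path is geodesic exactly when it crosses no wall twice. Two walls {\it cross} if all four intersections of their halves are non-empty, and then their labels are adjacent in $L$.

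\subsection{Hyperbolicity}
The first part of the next lemma is the criterion of Gromov and Moussong \cite{Gr,Mo}. We prove it because $S$ is infinite.

\begin{lemma}\label{lma:fine}
The graph $\mathcal K$ is hyperbolic. It is also fine: each edge lies in finitely many embedded circuits of any given length.
\end{lemma}

\Proof Consider two geodesics from $x$ to $y$, and vertices $u$ and $v$, one on each, at the same distance from $x$. Let $m$ be the median of $x,u,v$, so that $d(m,u)=d(m,v)$. A wall between $m$ and $u$ separates $\{m,v\}$ from $\{u,y\}$. A wall between $m$ and $v$ separates $\{m,u\}$ from $\{v,y\}$. So two such walls cross, and every label on a geodesic $[m,u]$ is adjacent to every label on a geodesic $[m,v]$. Since $L$ has no squares, one of these two sets of labels consists of pairwise adjacent vertices. The corresponding geodesic has length at most $3$, whence $d(u,v)\le6$. It follows that every geodesic triangle is uniformly close to a tripod centered at the median of its vertices. This proves hyperbolicity.

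Let $T$ be the set of labels of an embedded circuit of length $n$. Suppose that $T$ spans a disconnected subgraph of $L$. Then $W_T$ is a free product $W_{T_1}*W_{T_2}$ with $T=T_1\sqcup T_2$, and no embedded circuit of its Cayley graph uses letters from both factors. So $T$ spans a connected subgraph, and lies within distance $n$ in $L$ of any one of its elements. As $L$ is locally finite, $\mathcal K$ is fine.\eop

\subsection{A substitute for a manifold with boundary}
We use the following result of Bestvina and Mess \cite[Thm.\,1.2]{BM}, which allows torsion. Let $P$ be a Rips complex of a hyperbolic group, with large parameter. Then $P$ is contractible, $\overline P=P\cup\partial P$ is a compact absolute retract, and $\partial P$ is a $Z$-set in it. Thus $O\cap P\hookrightarrow O$ is a homotopy equivalence for every open $O\subset\overline P$. There is also a homotopy $h_t$ of $\overline P$ such that $h_0$ is the identity, $h_1$ is constant, and $h_t(\overline P)\subset P$ for $t>0$.

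Let $L'$ be the barycentric subdivision of $L$.

\begin{lemma}\label{lma:X}
There is a contractible locally finite CW complex $X$ containing $\Om=|L'|$ as a subcomplex, with a proper cocompact cellular action of $G$ extending the action on $\Om$. For every open set $B\subset\Om$, it satisfies
$$H^k_c\big((X\setminus\Om)\cup B\big)\cong\widetilde H^{k-1}(S^2\setminus B),$$
where the right side is reduced \v Cech cohomology.
\end{lemma}

\Proof For a simplex $\sigma$ of $L$, put $F_\sigma=\{g\in G: gS_0\cap\sigma\neq\emptyset\}$. These sets are finite, non-empty and of uniformly bounded diameter. So they are simplices of a Rips complex $P$ of $G$ with large parameter. The assignment $\sigma\mapsto F_\sigma$ is equivariant and preserves inclusions. It therefore defines a proper equivariant map $f:\Om\to P$, simplicial for the barycentric subdivisions. Let $X$ be its mapping cylinder, with $\Om$ identified with $\Om\times\{0\}$. It deformation retracts onto $P$.

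Extend $f$ by the identity of $\La$ to $\bar f:S^2\to\overline P$. If $x_n\in\Om$ tends to $\la\in\La$, then Lemma \ref{lma:limit} gives $f(x_n)=g_nf(y_n)\to\la$. So $\bar f$ is continuous. Its mapping cylinder $M$ is compact and contractible, and $X=M\setminus(\La\times[0,1])$.

The complement of $(X\setminus\Om)\cup B$ in $M$ is the compact set
$$A=\big((S^2\setminus B)\times\{0\}\big)\cup\big(\La\times[0,1]\big),$$
which deformation retracts onto $S^2\setminus B$. Hence the group to be computed is $\check H^k(M,A)\cong\widetilde H^{k-1}(S^2\setminus B)$.\eop

For $s\in S$, let $D_s\subset\Om$ be the closed star of $s$ in $L'$. For a simplex $\sigma$ of $L$, the union $D_\sigma=\bigcup_{s\in\sigma}D_s$ is a regular neighborhood of $\sigma$, hence a closed disk. Its interior is $B_\sigma=\Om\setminus\bigcup_{s\notin\sigma}D_s$. We put $B_\emptyset=\emptyset$.

For $x\in X$, let $S(x)=\{s:x\in D_s\}$. This set is empty or a simplex. It is constant on each open cell $c$, and we write $S(c)$ for its value. Define
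$$U=(W\times X)/\sim,\qquad\text{where }(w,x)\sim(w',x)\text{ if }w^{-1}w'\in W_{S(x)} .$$
This is a locally finite CW complex. It is covered by the copies $wX$ of $X$, and the cell $[w,c]$ lies in $w'X$ exactly when $w'\in wW_{S(c)}$. The group $\G$ acts on $U$ by $wg\cdot[u,x]=[w\,gug^{-1},gx]$. There are finitely many orbits of cells. The stabilizer of $[1,c]$ is $W_{S(c)}\rtimes G_c$, which is finite.

\begin{lemma}\label{lma:U}
The complex $U$ is acyclic. The space $H^k_c(U)$ has dimension one for $k=3$ and vanishes otherwise.
\end{lemma}

\Proof Let $U_n$ be the union of the $wX$ with $\ell(w)\le n$. Representing each cell by the shortest element of its coset gives, for $n\ge1$,
$$C_*(U_n,U_{n-1})\cong\bigoplus_{\ell(w)=n}C_*(X,D_{\In(w)}).$$
Each summand is acyclic, since $X$ and $D_{\In(w)}$ are contractible. As $U_0=X$, the complex $U$ is acyclic.

Next, let $E_n\subset C^*_c(U)$ be spanned by the cells $[w,c]$ such that every element of $wW_{S(c)}$ has length at most $n$, and let $E_{-1}=0$. If $c$ is a face of $c'$, then $S(c')\subset S(c)$. So the $E_n$ are subcomplexes, and they exhaust $C^*_c(U)$. Representing each cell by the longest element of its coset, we see that $E_n/E_{n-1}$ has as a basis the cells $[w,c]$ with $\ell(w)=n$ and $S(c)\subset\In(w)$. A coface of such a cell which is not in $wX$ belongs to $E_{n-1}$. Therefore
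$$H^*(E_n/E_{n-1})\cong\bigoplus_{\ell(w)=n}H^*_c\big((X\setminus\Om)\cup B_{\In(w)}\big).$$
If $w\ne1$, then $B_{\In(w)}$ is the interior of a closed disk, and the summand vanishes by Lemma \ref{lma:X}. For $w=1$ the same lemma gives $\widetilde H^{*-1}(S^2)$. Hence $H^*_c(U)\cong H^*(E_0)\cong\widetilde H^{*-1}(S^2)$.\eop

\Proof (Theorem \ref{thm:gamma}) The group $\G$ acts on $\mathcal K$ by $wg\cdot u=w\,gug^{-1}$. The stabilizer of the vertex $w$ is $wGw^{-1}$. If $w\ne1$, then $G\cap wGw^{-1}$ preserves the finite non-empty set of letters occurring in a reduced word for $w$, so it is finite. Thus $G$ is almost malnormal and edge stabilizers are finite. There are finitely many orbits of edges.

By Lemma \ref{lma:fine}, $\G$ is hyperbolic relative to $G$ in the sense of Bowditch \cite{Bo4}. Since $G$ is hyperbolic, so is $\G$ \cite[Cor.\,2.41]{Os}. The subgroup $G$ is a retract, hence undistorted, hence quasiconvex.

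The cell stabilizers of $U$ are finite and the coefficients are rational. So, by Lemma \ref{lma:U}, $C_*(U)$ is a resolution of $\Q$ by finitely generated projective $\Q\G$-modules. Moreover $\operatorname{Hom}_{\Q\G}(C_*(U),\Q\G)\cong C^*_c(U)$. Therefore $H^*(\G;\Q\G)\cong H^*_c(U)$, and Lemma \ref{lma:U} applies again.\eop

\section{Recognizing the sphere}\label{sec:sphere}

This section is independent of the previous ones. We adapt the approach of \cite[\S\,4]{BM} and \cite{Be} to groups with torsion.

\begin{theorem}\label{thm:sphere}
Let $\G$ be a hyperbolic group such that $H^k(\G;\Q\G)$ has dimension one for $k=3$ and vanishes for $k\ne3$. Then $\partial\G$ is homeomorphic to $S^2$.
\end{theorem}

We will use the Kline sphere characterization.

\begin{theorem}[Bing, \cite{Bi}]\label{thm:bing}
A non-degenerate locally connected metric continuum which is separated by each of its simple closed curves, and by no pair of points, is homeomorphic to $S^2$.
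\end{theorem}

Let $Z=\partial\G$, and let $P$ be a Rips complex of $\G$, with $\overline P$ and $h_t$ as in Section \ref{sec:refl}. We have $H^*_c(P)\cong H^*(\G;\Q\G)$. So $\G$ is one-ended, and $Z$ is a locally connected continuum \cite{BM,Sw}. Also $\check H^2(Z)\cong H^3_c(P)\neq0$.

Fix a non-empty closed set $A\subsetneq Z$ and put $V=Z\setminus A$. Consider the possibly infinite simplicial chains and cochains of $P$ whose supports accumulate at no point of $A$. They form complexes $C^V_*$ and $C_V^*$, with homology $H^V_*$ and cohomology $H_V^*$. Two sequences in $P$ at bounded distance from each other have the same accumulation points in $Z$; we use this freely.

\begin{lemma}\label{lma:dual}
We have $H_1^V\cong\check H^1(A)$.
\end{lemma}

\Proof The complex $C_c^{3-*}(P)$ is a bounded complex of finitely generated projective $\Q\G$-modules. Its homology is a one-dimensional module $\Q_\chi$, in degree $0$. The same holds for $C_*(P)\otimes\Q_\chi$. So these two complexes are chain homotopy equivalent over $\Q\G$.

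There are finitely many orbits of simplices. Hence each of the equivariant maps and homotopies involved sends a simplex to a combination of simplices at uniformly bounded distance from it. These maps therefore extend to infinite sums, satisfy the same identities there, and create no new accumulation points of supports. We conclude that $H_1^V\cong H^2_V$.

For an open neighborhood $O$ of $A$ in $\overline P$, let $N_O$ be the subcomplex made of the simplices contained in $O$. Then $C_V^*$ is the union of the complexes $C^*(P,N_O)$. We have $N_O\subset O\cap P$, and $O'\cap P\subset N_O$ for some smaller neighborhood $O'$. The $Z$-set property gives
$$H_V^2=\varinjlim H^2(P,O\cap P)=\varinjlim H^2(\overline P,O)=\check H^2(\overline P,A).$$
The last group is $\check H^1(A)$, because $\overline P$ is contractible.\eop

\begin{lemma}\label{lma:conn}
The set $V$ is connected if and only if $H_1^V=0$.
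\end{lemma}

\Proof Suppose that $V=V_1\sqcup V_2$ with $V_1$ and $V_2$ open and non-empty. A bi-infinite geodesic from $V_1$ to $V_2$ defines a cycle $z\in C_1^V$. Assume that $z=\partial c$ with $c\in C_2^V$, and let $Y$ be the subcomplex spanned by the support of $c$. It accumulates on a compact set $K\subset V$. Choose disjoint neighborhoods $N_1$ and $N_2$ in $\overline P$ of the compact sets $K\cap V_1$ and $K\cap V_2$. All but finitely many simplices of $Y$ lie in $N_1$ or in $N_2$. Let $u$ be the indicator function of the vertices of $Y$ in $N_2$. Then $\delta u$ is a finitely supported cocycle on $Y$, so it vanishes on $\partial c$. But its value on $z$ is $1$. This contradiction shows that $H_1^V\ne0$.

Suppose now that $V$ is connected. Let $z\in C_1^V$ be a cycle, and let $Y$ be the subcomplex spanned by its support. Since $V$ is connected, locally connected and locally compact, there is a non-empty compact connected set $K\subset V$ containing all the accumulation points of $Y$ in $Z$. Then $Y\cup K$ is compact.

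Let $Y'\supset Y$ be the union of the simplices of $P$ which meet the compact set $\bigcup_t h_t(Y\cup K)$. That set meets $Z$ only in $K$, so $Y'\cup K$ is compact. The inclusion of $Y\cup K$ in $Y'\cup K$ is null-homotopic. Consider the commutative diagram
$$\begin{array}{ccc}
H^1_c(Y')=\check H^1(Y'\cup K,K)&\longrightarrow&\check H^1(Y'\cup K)\\
\downarrow&&\downarrow\\
H^1_c(Y)=\check H^1(Y\cup K,K)&\longrightarrow&\check H^1(Y\cup K).
\end{array}$$
The right arrow is zero. The bottom arrow is injective because $K$ is connected. So the left arrow is zero. Over a field, locally finite homology is the dual of compactly supported cohomology. Hence $z$ bounds a possibly infinite chain in $Y'$, and this chain belongs to $C_2^V$.\eop

\Proof (Theorem \ref{thm:sphere}) Let $A\subset Z$ be a simple closed curve or a pair of points. Then $A\neq Z$, since $\check H^2(Z)\ne0$. By Lemmas \ref{lma:dual} and \ref{lma:conn}, $A$ separates $Z$ exactly when $\check H^1(A)\ne0$. So Theorem \ref{thm:bing} applies.\eop

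\section{Characterizations of convex-cocompact Kleinian groups}\label{sec:char}

\subsection{Planar actions}
We first collect the results of the previous sections.

\Proof (Theorem \ref{thm:embed}) If $\La=S^2$, take $G$ itself. Otherwise take $\G=W\rtimes G$ and apply Theorems \ref{thm:gamma} and \ref{thm:sphere}.\eop

\Proof (Theorem \ref{thm:conj}) If $\La=S^2$, then Theorem \ref{thm:cannon} gives a cocompact action of $G$ on $\HH^3$. The orbit map induces an equivariant homeomorphism $S^2=\partial G\to\cbar$, as required.

Assume that $\Om\ne\emptyset$. By Theorem \ref{thm:cannon}, $\G=W\rtimes G$ acts properly and cocompactly on $\HH^3$, and we identify $\partial\G$ with $\cbar$. The quasiconvex subgroup $G$ acts convex-cocompactly. There is an equivariant homeomorphism $\varphi$ from $\La$ onto its limit set $\La'\subset\cbar$. We have to extend $\varphi$ over $\Om$.

\smallskip
\noindent{\bf 1.} {\it The action is faithful and each $s\in S$ is a reflection.}
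An element $\gamma$ of the finite kernel commutes with a finite index subgroup of $\G$. By almost malnormality, it lies in every conjugate of $G$. In particular $\gamma\in G\cap sGs$ for all $s\in S$, so $\gamma$ fixes every vertex of $L$. It is then the identity on $\Om$, hence on $S^2$.

Each $s\in S$ centralizes the subgroup generated by its link. This is the reflection group of a right-angled polygon with at least five sides, so it is non-elementary. Thus $s$ fixes at least three points of $\cbar$, and it is the reflection in a plane. For each conjugate $r\in W$ of a generator, let $H_r$ be its plane and $C_r$ the boundary circle of $H_r$.

\smallskip
\noindent{\bf 2.} {\it For $w\in W$, the set $w\La'$ lies in one component of $\cbar\setminus C_r$. This component differs from the one containing $\La'$ exactly when the wall of $r$ separates $1$ from $w$.}
The quasiconvex subgroups $wGw^{-1}$ and $(rw)G(rw)^{-1}$ have finite intersection, so their limit sets are disjoint \cite{GMRS}. Hence $r$ fixes no point of $w\La'$.

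Let $W^\pm$ be the two halves of the wall of $r$, and let $Z^\pm\subset\partial\G$ be the set of accumulation points of $W^\pm G\subset\G$. These two closed sets cover $\cbar$ and are exchanged by $r$. In the Cayley graph of $\G$, an edge from $W^+G$ to $W^-G$ has the form $\{\gamma,\gamma s\}$ with $s\in S_0$ and $\gamma s=r\gamma$.

Let $\xi\in Z^+\cap Z^-$, and join by geodesics two sequences tending to $\xi$, one from each side. These geodesics contain points $\gamma_n\to\xi$ with $d(\gamma_n,r\gamma_n)=1$. So $r\xi=\xi$, that is, $\xi\in C_r$. It follows that $Z^+\setminus C_r$ and $Z^-\setminus C_r$ are the two components of $\cbar\setminus C_r$. Since $w\La'\subset Z^\pm$ for $w\in W^\pm$, the claim is proved.

\smallskip
\noindent{\bf 3.} {\it The fundamental polyhedron.}
The planes $H_r$ form a locally finite $\G$-invariant family. They cut $\HH^3$ into convex chambers, which $W$ permutes transitively. By Step 2, the convex hull $\mathcal C$ of $\La'$ meets none of the planes, so it lies in the interior of a closed chamber $\Pi$. Since $G$ preserves $\mathcal C$, it preserves $\Pi$.

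By Step 2 again, exactly $\ell(w)$ planes separate $\Pi$ from $w\Pi$. So the stabilizer of $\Pi$ in $\G$ is $G$, and the chambers adjacent to $\Pi$ are the $s\Pi$ with $s\in S$. Thus $\Pi$ is a fundamental polyhedron for $W$, and its two-dimensional faces are the sets $\Pi\cap H_s$. By the theory of discrete reflection groups \cite{Vi}, \cite[Ch.\,6]{Da3}, the faces indexed by $T\subset S$ meet exactly when $W_T$ is finite. They then meet in a face of codimension $|T|$. So the cell structure of $\partial\Pi$ is dual to $L$, equivariantly.

The quotient $\Pi/G=\HH^3/\G$ is compact. Hence $\Pi$ accumulates at infinity only on $\La'$. The faces are locally finite and have finite stabilizers, so they are compact. Subdividing them at their barycenters, taken in the hyperboloid model, yields an equivariant homeomorphism $\Om=|L'|\to\partial\Pi$.

\smallskip
\noindent{\bf 4.} {\it The conjugacy.}
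For $y\in\partial\Pi$, take the ray which starts at the point of $\mathcal C$ nearest to $y$ and passes through $y$. Its endpoint lies in $\cbar\setminus\La'$ and depends continuously on $y$. Conversely, each point of $\cbar\setminus\La'$ is the endpoint of exactly one ray normal to $\mathcal C$. This ray starts in the interior of $\Pi$ and leaves $\Pi$, so it meets $\partial\Pi$ exactly once, by convexity. We obtain a continuous equivariant bijection between the surfaces $\partial\Pi$ and $\cbar\setminus\La'$, which is therefore a homeomorphism.

Composing with Step 3, we extend $\varphi$ to an equivariant bijection $S^2\to\cbar$ which is continuous on $\Om$. Let $x_n\in\Om$ tend to $\la\in\La$, and write $x_n=g_ny_n$ as in Lemma \ref{lma:limit}. The points $\varphi(y_n)$ stay in a compact subset of $\cbar\setminus\La'$, so $\varphi(x_n)=g_n\varphi(y_n)$ tends to $\varphi(\la)$. Thus $\varphi$ is continuous, hence a homeomorphism.\eop

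\Proof (Corollary \ref{cor:ms}) Hruska and Walsh prove the following \cite[Thm.\,1.3]{HW}. Suppose that the action of a relatively hyperbolic pair $(G,\mathcal P)$ on its boundary extends to a convergence action on $S^2$. Let $\mathcal P'\subset\mathcal P$ be invariant under conjugation and contain all the non-hyperbolic members. Then the action on $\partial(G,\mathcal P')$ extends to a convergence action on $S^2$ covering the first one. With $\mathcal P'=\emptyset$, the covering action is topologically convex-cocompact, and Theorem \ref{thm:conj} applies to it.\eop

\subsection{Groups with planar boundaries}
A hyperbolic group $G$ splits over finite groups with quasiconvex vertex groups which are finite or one-ended \cite{Du}. Each one-ended vertex group which is not virtually Fuchsian has a JSJ decomposition \cite{Bo2}. Following \cite{Ha}, we call {\it rigid groups} of $G$ the stabilizers of the rigid vertices of these decompositions. They are non-elementary and quasiconvex. We use three results, none of which has a hypothesis on torsion.

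\begin{theorem}[Ha\"{\i}ssinsky, \cite{Ha}]\label{thm:ha}\
\begin{enumerate}
\item[(a)] {\rm (Thm.\,1.2)} A finitely generated group which embeds quasi-isometrically in $\HH^3$ is virtually a convex-cocompact Kleinian group.
\item[(b)] {\rm (Prop.\,6.2)} Let $H$ be a rigid group of a hyperbolic group with planar boundary. Then the action of $H$ on $\partial H$ extends to a convergence action on $S^2$ with limit set $\partial H$.
\item[(c)] {\rm (Prop.\,9.1)} Let $G$ be a non-elementary hyperbolic group with planar boundary. If $\confdim H<2$ for every rigid group $H$ of $G$, then $G$ is virtually a convex-cocompact Kleinian group.
\end{enumerate}
\end{theorem}

\Proof (Theorem \ref{thm:main}) An elementary group is virtually trivial or virtually $\Z$, so we may assume that $G$ is non-elementary. If $\partial G$ is homeomorphic to $S^2$, apply Theorems \ref{thm:cannon} and \ref{thm:ha}\,(a).

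Otherwise $\partial G$ is homeomorphic to a proper subset of $S^2$. Let $H$ be a rigid group. Its boundary embeds in $\partial G$, so it is not a sphere. The action given by Theorem \ref{thm:ha}\,(b) has a finite kernel $F$, and $H/F$ is topologically convex-cocompact. By Theorem \ref{thm:conj}, $H/F$ is isomorphic to a convex-cocompact discrete subgroup of $\Isom(\HH^3)$ whose limit set is not $\cbar$.

With the spherical metric, this limit set is Ahlfors regular of dimension less than $2$ \cite{Su}. This metric belongs to the conformal gauge of $H$, because the orbit map $H\to\HH^3$ is a quasi-isometric embedding. So $\confdim H<2$, and Theorem \ref{thm:ha}\,(c) completes the proof.\eop

\Proof (Corollary \ref{cor:qi}) Such a group is hyperbolic and its boundary embeds in $\partial Y$. So Theorem \ref{thm:main} applies.\eop

\Proof (Corollary \ref{cor:kur}) Split $G$ over finite groups, with finite or one-ended vertex groups $G_v$. The non-degenerate components of $\partial G$ are the translates of the boundaries of the one-ended $G_v$.

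Suppose that $\partial G$ contains neither graph. The boundary of a one-ended $G_v$ is a locally connected continuum without cut points \cite{BM,Sw}. By Claytor's theorem, such a continuum is planar if it contains no $K_5$ and no $K_{3,3}$ \cite{Cl}. By Theorem \ref{thm:main} and Selberg's lemma, each $G_v$ has a torsion-free normal subgroup $N_v$ of finite index which is the fundamental group of a compact $3$-manifold. We take $N_v$ trivial when $G_v$ is finite.

The edge groups inject into the quotients $G_v/N_v$. So $G$ maps onto the fundamental group of the graph of finite groups with vertex groups $G_v/N_v$, which is virtually free. The preimage of a free subgroup of finite index is a free product of finitely many conjugates of the $N_v$ and of a finitely generated free group. It is the fundamental group of a connected sum of compact $3$-manifolds.

Conversely, we may assume that $G$ is the fundamental group of a compact orientable $3$-manifold. Cut it along essential spheres and compressing disks, and cap off the spheres. Then $G$ is a free product of finite groups, cyclic groups, and one-ended fundamental groups of compact irreducible manifolds. The latter contain no $\Z^2$, so they are convex-cocompact Kleinian groups by the geometrization theorem of Thurston and Perelman. Every component of $\partial G$ is therefore planar, and contains neither graph.\eop

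Our method does not treat parabolic subgroups containing $\Z^2$, because $\G$ is then no longer hyperbolic. When the limit set is the whole sphere and the parabolic subgroups are free abelian, Groves, Manning and Sisto deduce from Cannon's conjecture that the group is Kleinian \cite{GMS}. Their proof uses Dehn fillings with virtually cyclic quotients, and these do not exist for a cusp group containing a rotation of order $3$ or $4$.

\smallskip
\noindent{\bf Question.---} {\em Is every geometrically finite convergence group of $S^2$ with virtually abelian parabolic subgroups conjugate to a subgroup of $\Isom(\HH^3)$?}

\end{document}
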